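\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rmk}[Thm]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\D{\mathbb D}
\def\E{\mathbb E}\def\P{\mathbb P}\def\eps{\varepsilon}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cJ{\mathcal J}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cD{\mathcal D}\def\cV{\mathcal V}
\def\bB{\mathbf B}\def\bI{\mathbf I}\def\bZ{\mathbf Z}
\def\bx{\mathbf x}\def\bv{\mathbf v}\def\indc{\mathbf 1}
\def\fd{\mathfrak d}\def\fg{\mathfrak g}
\DeclareMathOperator{\Law}{Law}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Uniform-in-time derivation of the fluctuating Boltzmann equation]{Uniform-in-time derivation at equilibrium of the fluctuating Boltzmann equation}
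\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a periodic gas of hard spheres at equilibrium, in any dimension $d\geq2$. We couple its fluctuation field with the stationary solution of the fluctuating Boltzmann equation so that their mean square distance vanishes in the low density limit, uniformly over all times $t\geq 0$. Earlier derivations stop at times given by an iterated logarithm of the diameter. The proof combines an expansion in Wick products on bounded times with a shadowing argument and an entropy estimate for the hard sphere billiard.
\end{abstract}
\maketitle

\section{Introduction}

This paper removes the time restriction from the derivation of the fluctuating Boltzmann equation at equilibrium. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} obtained this equation for hard spheres of diameter $\eps$ in dimension $d\geq3$, and controlled the moments of the fluctuation field up to times $O(\log\log|\log\eps|)$. We prove that the convergence is uniform on the whole half-line $t\geq0$, for every $d\geq2$.

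At such times, collision trees contain every particle of the gas, and we do not try to expand them. We show instead that the fluctuation field forgets the past of the deterministic dynamics, apart from the conserved quantities, after a time which does not depend on $\eps$.

\subsection{The model}
Let $\D=\T^d\times\R^d$. A configuration of $N$ spheres is a point $Z=(X,V)\in\D^N$ whose positions are at mutual distances larger than $\eps$; we write $\chi(Z)$ for the indicator function of this condition. Spheres move freely until two of them touch. If $\omega$ is the unit vector joining their centers, their velocities $v,v_*$ are then replaced by
\begin{equation}\label{scatt}
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\end{equation}
Almost every orbit has finitely many collisions in bounded time, all binary, transversal and at distinct times \cite{Al}. This defines a flow $\Phi_t$, which preserves the grand canonical measure $\P$ with densities
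\[
\frac1{\mathcal Z^\eps}\frac{\mu^N}{N!}\,\chi(Z)\prod_{i=1}^NM(v_i),\qquad M(v)=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad \mu=\eps^{-(d-1)} .
\]
We write $\E$ for the expectation and $\|\cdot\|_2$ for the norm of $L^2(\P)$. All limits are taken as $\eps\to0$, unless stated otherwise.

\subsection{State of the art}
For $h$ in $L^2_M=L^2(\D,M\,dx\,dv)$, the fluctuation field is
\[
\zeta^\eps_t(h)=\mu^{-1/2}\Big(\sum_ih(z_i(t))-\E\sum_ih(z_i(t))\Big).
\]
Set $\Delta h=h(x,v')+h(x,v_*')-h(x,v)-h(x,v_*)$. The linearized Boltzmann operator acts on test functions by
\[
Lh=v\cdot\nabla_xh+\int\Delta h\,((v-v_*)\cdot\omega)_+M(v_*)\,dv_*d\omega .
\]
The collision frequency $a(v)=\int((v-v_*)\cdot\omega)_+M(v_*)dv_*d\omega$ satisfies $0<a_0\leq a(v)\leq C(1+|v|)$. The operator $L$ generates a contraction semigroup on $L^2_M$, and $h_t=e^{tL}h$ satisfies
\begin{equation}\label{energy}
\|h\|^2-\|h_t\|^2=\frac12\int_0^t\!\!\int(\Delta h_{t'})^2M(v)M(v_*)((v-v_*)\cdot\omega)_+\,dx\,dv\,dv_*d\omega\,dt'.
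\end{equation}
Let $\Pi$ be the orthogonal projection on the span of $1,v,|v|^2$. It is classical \cite{Uk,MN} that
\begin{equation}\label{decay}
e^{tL}h\to\Pi h\quad\text{in }L^2_M\text{ as }t\to\infty .
\end{equation}
Indeed, on the Fourier mode $k$ the operator $L$ is a compact perturbation of $2\pi ik\cdot v-a(v)$. By \eqref{energy}, an eigenfunction with imaginary eigenvalue is a collision invariant, and this forces $k=0$.

The stationary solution $\zeta$ of the fluctuating Boltzmann equation is the centered Gaussian process with
\[
\E\big[\zeta_{t'}(g)\,\zeta_{t'+t}(h)\big]=\langle g,e^{tL}h\rangle_{L^2_M},\qquad t\geq0.
\]
It solves $d\zeta_t(h)=\zeta_t(Lh)dt+d\mathcal W_t(h)$, where the noise $\mathcal W$ is white in time and its covariance is the quadratic form in \eqref{energy}.

For short times, the convergence of the covariance of $\zeta^\eps$ was deduced from Lanford's method \cite{La} in \cite{BLLS,Sp}, and the convergence of the process was proved in \cite{BGSS3}. The covariance at arbitrary fixed times was obtained in \cite{BGSR} for $d=2$, and in \cite{BGSS2} for $d\geq3$, where times $o((\log|\log\eps|)^{1/4})$ are allowed; see also \cite{LB}. The result closest to ours is the following.

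\begin{Thm}[\cite{BGSS}]\label{old}
Let $d\geq3$. Then $\zeta^\eps$ converges in law to $\zeta$ on every bounded time interval. Its moments satisfy Wick's rule asymptotically on intervals of length $O(\log\log|\log\eps|)$.
\end{Thm}

Away from equilibrium, Deng, Hani and Ma \cite{DHM1,DHM2} derived the Boltzmann equation on the lifespan of its regular solution; on $\T^2$ and $\T^3$ they allow times $\ll(\log|\log\eps|)^{1/2}$. Building on their work, \cite{OAI} proves the corresponding finite-dimensional central limit theorem in $\R^3$, on fixed time intervals. We know of no kinetic limit for the interacting gas at positive density which goes beyond iterated logarithms of $\eps$. Polynomial times have been reached for the random Lorentz gas \cite{LT}. For fixed $\eps$, the ergodic theory of hard balls \cite{Si} describes the limit $t\to\infty$, but with no uniformity in the number of particles. We do not use it.

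\subsection{Statement of the result}

\begin{Thm}[\bf Uniform-in-time convergence of the fluctuation field]\label{main}
Let $d\geq2$. For each $\eps$, the hard sphere gas at equilibrium and the process $\zeta$ can be realized on one probability space, in such a way that for every $h\in L^2_M$
\[
\lim_{\eps\to0}\ \sup_{t\geq0}\ \E\big|\zeta^\eps_t(h)-\zeta_t(h)\big|^2=0 .
\]
\end{Thm}

H\"older's inequality and the moment bounds of Lemma \ref{wick}(iii) give the following consequence.

\begin{Cor}\label{cor}
Let $d\geq2$. For $g,h\in L^2_M$,
\[
\sup_{t\geq0}\big|\E[\zeta^\eps_0(g)\zeta^\eps_t(h)]-\langle g,e^{tL}h\rangle\big|\to0 .
\]
For any $P\geq1$ and any bounded $h_1,\dots,h_P$,
\[
\sup_{\theta_1,\dots,\theta_P\geq0}\Big|\E\prod_{p=1}^P\zeta^\eps_{\theta_p}(h_p)-\E\prod_{p=1}^P\zeta_{\theta_p}(h_p)\Big|\to0 .
\]
\end{Cor}

The tightness estimate of \cite{BGSS3} holds for $d\geq2$ and extends to bounded intervals by stationarity. Hence the convergence in law in Theorem \ref{old} also holds for $d=2$.

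\begin{Rmk}
The supremum in Theorem \ref{main} cannot be moved inside the expectation. If $h$ is bounded and $h\neq\Pi h$, then $\zeta^\eps_t(h)$ is bounded in $t$, whereas $\zeta_t(h)$ is almost surely unbounded.
\end{Rmk}

\begin{Rmk}
Our proof gives no rate of convergence, and it keeps the mean free path comparable to the size of the box. It therefore does not enlarge the known range of Knudsen numbers in hydrodynamic limits.
\end{Rmk}

Section \ref{s:strategy} reduces Theorem \ref{main} to three propositions. The first concerns bounded times and is proved in Sections \ref{s:finite} and \ref{s:kick}, without using Theorem \ref{old}. The other two concern the billiard dynamics and are proved in Sections \ref{s:shadow} and \ref{s:entropy}. The geometric and static estimates are postponed to Sections \ref{s:geom} and \ref{s:static}.

\section{Elements of strategy}\label{s:strategy}

\subsection{Itineraries and loss of memory}
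Fix a time step $\tau\in(0,1]$, independent of $\eps$. Cut $\D^N$ into cubic cells of side $1/\lceil\eps^{-d}\rceil$. Given $Z=(X,V)$, lift $X$ to $[0,1)^{dN}$ and let it move in $\R^{dN}$ during a time $\tau$. This motion is a billiard outside the convex cylinders $\{|x_i-x_j-k|\leq\eps\}$, $k\in\Z^d$. The \emph{symbol} $\alpha(Z)$ consists of $N$, the cell of $Z$, the ordered list of the cylinders which are hit, and the integer part of the final position. The sequence $\alpha_k=\alpha\circ\Phi_{k\tau}$ is the \emph{itinerary}. We define the past and the recent past by
\[
\cP=\sigma(\alpha_k:k<0),\qquad \cR=\sigma(\alpha_k:-n\leq k<0),\qquad n=\lceil\eps^{-d}\rceil .
\]

Let $h_1,\dots,h_r$ be of the form $g-\Pi g$ with $g\in C_c^\infty(\D)$. Define $\hat\zeta^\eps_{k\tau}$ like $\zeta^\eps_{k\tau}$, with the configuration replaced by the center of its cell. It is a function of $\alpha_k$. On the $h_j$ and on $1,v,|v|^2$, it differs from $\zeta^\eps_{k\tau}$ by $O(\mu^{1/2}\eps^d)=o(1)$ in $L^2(\P)$. For integers $s<\ell$ consider the \emph{block}
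\[
\bB=\big(\hat\zeta^\eps_{k\tau}(h_j)\big)_{s\leq k<\ell,\ j\leq r},
\]
and let $\fg$ be the law of the corresponding block of $\zeta$. The distance $\dist(y,y')$ between two blocks is the average over $(k,j)$ of $\min(1,|y_{kj}-y'_{kj}|)$. The associated Wasserstein distance is denoted by $\fd$. It is convex, and bounded by the total variation distance $d_{\rm TV}$.

\begin{Prop}\label{mixing}
Let $\eta>0$. If $s$ is large enough, then for every $\ell>s$
\[
\limsup\ \E\,\fd\big(\Law(\bB\,|\,\cP),\fg\big)\leq4\eta .
\]
\end{Prop}

The essential point is that $s$ depends neither on $\eps$ nor on $\ell$.

\subsection{The three steps}
Given an integer $K\geq1$, the \emph{kick} $\kappa$ leaves the positions unchanged and replaces $V$ by
\[
V\cos\lambda+U\sin\lambda,\qquad\lambda=\eps^{K+1/2},
\]
where $U$ is an independent standard Gaussian vector. It preserves $\P$. The kick is only a tool of the proof: the dynamics in Theorem \ref{main} is deterministic.

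Each collision amplifies a perturbation by a factor of order $1/\eps$. A kick at time $0$ therefore randomizes the fluctuation field after a bounded time.

\begin{Prop}\label{p:kick}
Let $K\geq1$ and $\eta>0$. If $s$ is large enough, then for every $\ell>s$
\[
\limsup\ \E\,\fd\big(\Law(\bB\circ\kappa\,|\,Z),\fg\big)\leq4\eta .
\]
\end{Prop}

On the other hand, a kicked orbit is shadowed by a true orbit for polynomially long times, and the shadowing map almost preserves the measure.

\begin{Prop}\label{p:shadow}
There is $K=K(d,\tau)$ such that, for every $\ell$, the total variation distance between the laws of
\[
(\alpha_{-n},\dots,\alpha_{-1},\alpha_0,\dots,\alpha_{\ell-1})\quad\text{and}\quad(\alpha_{-n},\dots,\alpha_{-1},\alpha_0\circ\kappa,\dots,\alpha_{\ell-1}\circ\kappa)
\]
tends to zero.
\end{Prop}

Finally, once the recent past is known, the remote past gives almost no further information.

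\begin{Prop}\label{p:entropy}
For every $\ell$,
\[
\E\,d_{\rm TV}\big(\Law(\alpha_0,\dots,\alpha_{\ell-1}\,|\,\cP),\ \Law(\alpha_0,\dots,\alpha_{\ell-1}\,|\,\cR)\big)\to0 .
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{mixing}]
Take $K$ from Proposition \ref{p:shadow}, and then $s$ from Proposition \ref{p:kick}. Up to errors which vanish in mean total variation, Proposition \ref{p:entropy} replaces $\Law(\bB|\cP)$ by $\Law(\bB|\cR)$, and Proposition \ref{p:shadow} replaces the latter by $\Law(\bB\circ\kappa|\cR)$. This law is an average of the laws $\Law(\bB\circ\kappa|Z)$, so we conclude by the convexity of $\fd$.
\end{proof}

\subsection{The coupling}
We deduce Theorem \ref{main} by a block construction, familiar from Ornstein's theory \cite{Sh}. We use two facts proved in Section \ref{s:finite}: the convergence of $\zeta_0^\eps$ to $\zeta_0$ (Lemma \ref{wick}), and the continuity estimate
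\begin{equation}\label{cont}
\lim_{\tau\to0}\ \limsup_{\eps\to0}\ \sup_{0\leq t\leq\tau}\|\zeta^\eps_t(h)-\zeta^\eps_0(h)\|_2=0,\qquad h\in L^2_M .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $h_1,\dots,h_r$ and $\eta\in(0,1)$. Choose $\tau$ so that, for small $\eps$, the supremum in \eqref{cont} and its analogue for $\zeta$ are at most $\eta$ for each $h_j$. Choose $s$ as in Proposition \ref{mixing}, and so large that $\|e^{s\tau L}h_j\|\leq\eta$. Take $\ell\geq s/\eta$.

Let $\bB_i$, $i\geq0$, be the block $\bB$ shifted by $i\ell$ steps. Let $c^\eps$ be the vector of values of $\hat\zeta^\eps_{-\tau}$ on $1,v,|v|^2$. Both $c^\eps$ and the earlier blocks are measurable with respect to $\cP_i=\sigma(\alpha_k:k<i\ell)$. Using a fresh independent random variable for each $i$, we couple $\bB_i$ optimally, given $\cP_i$, with a vector $\tilde\bB_i$ of conditional law $\fg$. Then $c^\eps,\tilde\bB_0,\tilde\bB_1,\dots$ are independent. By stationarity and Proposition \ref{mixing}, $\E\dist(\bB_i,\tilde\bB_i)\leq5\eta$ for all $i$ when $\eps$ is small.

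The same construction applies to $\zeta$ and its vector $c$ of conserved quantities. Indeed, given $(\zeta_t)_{t\leq0}$, the block of $\zeta$ is the sum of $(\zeta_0(e^{k\tau L}h_j))_{k,j}$ and of a Gaussian vector with a fixed law. Its conditional law is thus at mean $\fd$-distance at most $2\eta$ from $\fg$.

Since $c^\eps\to c$ in law, we can couple these two vectors so that $c^\eps-c\to0$ in probability. Take one sequence $(\tilde\bB_i)$ independent of both. Then draw the gas conditionally on $(c^\eps,(\tilde\bB_i))$, and $\zeta$ conditionally on $(c,(\tilde\bB_i))$. Corresponding blocks of the two processes are now at mean distance at most $7\eta$.

Finally shift both processes by a common independent time, uniform in $\{0,\tau,\dots,(\ell-1)\tau\}$. This does not change their laws. The mean error at a time $k\tau$ becomes an average over $\ell$ consecutive steps. These steps meet at most two blocks, and only $s$ of them lie outside the blocks. By the choice of $\tau$ and $\ell$, for small $\eps$,
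\[
\sup_{t\geq0}\E\min\big(1,|\zeta^\eps_t(h_j)-\zeta_t(h_j)|\big)\leq Cr\eta,\qquad j\leq r .
\]
The same quantity tends to zero for $1,v,|v|^2$, since these fields do not depend on time.

A diagonal argument in $r$ and $\eta$ gives couplings for which this supremum vanishes on a dense set of test functions. By Lemma \ref{wick}(iii) and stationarity, $\|\zeta^\eps_t(h)\|_2\leq\sqrt2\|h\|$, and the variables $\zeta^\eps_t(h)^2$ are uniformly integrable. The theorem follows.
\end{proof}

\section{Transport of the fluctuation structure on bounded times}\label{s:finite}

As in \cite{BGSS2,BGSS}, we pull observables back to time zero and measure the errors in $L^2(\P)$. However, we do not estimate any remainder. We compute a weak limit for short times, and check that it is an isometry. Since the flow acts isometrically on $L^2(\P)$, the convergence is then strong, and it can be iterated.

\subsection{Wick products}
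Here a configuration is viewed as a finite set $\xi\subset\D$. Let $\nu=\mu M\,dx\,dv$. For a function of finite sets, write $\int f(S)dS=\sum_{m\geq0}\frac1{m!}\int f\,d\nu^{\otimes m}$. The definition of $\P$ gives the Georgii--Nguyen--Zessin identity
\begin{equation}\label{gnz}
\E\sum_{B\subset\xi}F(B,\xi\setminus B)=\int\E\big[\chi(\xi\cup B)F(B,\xi)\big]dB .
\end{equation}
The correlation function $\rho(S)=\E\chi(\xi\cup S)$ is at most $1$. A ball of radius $\eps$ in position has $\nu$-measure $O(\eps)$, so that
\begin{equation}\label{rho}
\rho(S)\geq1-C|S|\eps\quad\text{if }\chi(S)=1 .
\end{equation}

A \emph{local kernel} is a family of real functions $f=f^\eps$ which vanish unless $\chi(S)=1$ and $1\leq|S|\leq C$, and satisfy
\begin{equation}\label{local}
\sup_{A\neq\emptyset}\int|f(A\cup Y)|\,dY\leq C ,
\end{equation}
with $C$ independent of $\eps$. In particular $|f|\leq C$ and $\int|f|dS\leq C\mu$. We set
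\[
I(f)=\sum_{B\subset\xi}\int(-1)^{|Y|}f(B\cup Y)\,dY,\qquad
\tilde I(f)=\sum_{B\subset\xi}\int(-1)^{|Y|}f(B\cup Y)\chi(\xi\cup Y)\,dY .
\]
With $D_AF(\xi)=\sum_{B\subset A}(-1)^{|A\setminus B|}F(\xi\cup B)$, identity \eqref{gnz} yields
\begin{equation}\label{ibp}
\E[F\,\tilde I(f)]=\int f(A)\,\E\big[\chi(\xi\cup A)D_AF\big]dA .
\end{equation}
Thus $\E\tilde I(f)=0$. Taking $F=\sum_{S\subset\xi}g(S)$, we see that the signed measure $\tilde I(f)\P$ has correlation functions
\begin{equation}\label{corr}
\rho(S)\sum_{A\subset S}f(A).
\end{equation}
The next lemma is proved in Section \ref{s:static}.

\begin{Lem}\label{wick}
Let $f$ be a local kernel, $F=\mu^{-1/2}(I(f)-\E I(f))$ and $\sigma_\eps^2=\mu^{-1}\int f^2dS$.
\begin{itemize}
\item[(i)] $\|F-\mu^{-1/2}\tilde I(f)\|_2\to0$.
\item[(ii)] $\E F^2=\sigma_\eps^2+o(1)$ and $\E e^{iF}=e^{-\sigma_\eps^2/2}+o(1)$.
\item[(iii)] For small $\eps$, $\|\zeta_0^\eps(h)\|_2\leq\sqrt2\|h\|$. If $h$ is bounded, each moment of $\zeta^\eps_0(h)$ is bounded uniformly in $\eps$.
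\end{itemize}
The same holds if the particles carry independent marks, with a common law which may depend on $\eps$ and is included in $\nu$.
\end{Lem}

\subsection{Histories}
A \emph{history} $\gamma$ with $m\geq2$ leaves is built backward in time. It has $m-1$ \emph{vertices}, at times $t_1>\dots>t_{m-1}>0$.
\begin{itemize}
\item At the \emph{root}, at time $t_1$, particles $1$ and $2$ are placed at $x\mp\eps\omega_1/2$, with incoming velocities $v_1,v_2$, meaning that $(v_1-v_2)\cdot\omega_1>0$.
\item Between vertices, all particles move freely.
\item At time $t_j$, $j\geq2$, particle $j+1$ is adjoined to a \emph{parent} $p_j\leq j$, at position $x_{p_j}+\eps\omega_j$ and with velocity $u_j$. We require $b_j=(u_j-v_{p_j}(t_j^+))\cdot\omega_j\neq0$. If $b_j>0$, the vertex is \emph{real} and \eqref{scatt} is applied to the pair. If $b_j<0$, it is \emph{virtual} and the velocities are unchanged.
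\end{itemize}
The \emph{leaves} are the particles at time $0$, and they form a set $Z^\eps(\gamma)$. Read forward, the particles meet in pairs, and at each vertex below the root the adjoined particle disappears. Let $\Gamma$ be the space of parameters, modulo the exchange of particles $1$ and $2$, with the measure
\[
d\gamma=\tfrac12M(v_1)M(v_2)((v_1-v_2)\cdot\omega_1)_+\,dx\,dv_1dv_2d\omega_1dt_1\prod_{j\geq2}M(u_j)|b_j|\,dt_jdu_jd\omega_j .
\]
Set $\cH=L^2_M\oplus L^2(\Gamma)$, with the dense subspace $\cD=C_c(\D)\oplus C_c(\Gamma)$. For $\varphi\in\cD$ define
\[
\varphi^\eps(\{z\})=\varphi(z),\qquad\varphi^\eps(S)=\chi(S)\sum_{\gamma:\,Z^\eps(\gamma)=S}\varphi(\gamma)\quad(|S|\geq2),
\]
and $\bI(\varphi)=\mu^{-1/2}(I(\varphi^\eps)-\E I(\varphi^\eps))$. For $h\in C_c(\D)$ we have $\bI(h)=\zeta_0^\eps(h)$. Each vertex contributes its cross-section times $\eps^{d-1}$ to the Jacobian of $\gamma\mapsto Z^\eps(\gamma)$, as in \cite[Section 3.2]{BGSS}. Hence
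\begin{equation}\label{change}
\int_{|S|\geq2}\varphi^\eps(S)f(S)\,dS=\mu\int_\Gamma\varphi(\gamma)\,(\chi f)(Z^\eps(\gamma))\,d\gamma .
\end{equation}

A \emph{sub-history} of $\gamma$ is obtained by choosing a vertex as the new root, and following its two incoming particles backward. Each vertex met on the way is either kept or erased. If it is kept, the particle adjoined there is followed as well. Only virtual vertices may be erased, and then the adjoined particle is removed with all its descendants. The leaves of a sub-history are leaves of $\gamma$. The next lemma, proved in Section \ref{s:geom}, gives a converse.

\begin{Lem}\label{generic}
\begin{itemize}
\item[(i)] If $\varphi\in\cD$, then $\varphi^\eps$ is a local kernel.
\item[(ii)] Let $\Gamma_0\subset\Gamma$ be compact. For almost every $\gamma$ and for $\eps$ small enough, the particles of $\gamma$ come within distance $\eps$ only at the vertices, and every $\gamma'\in\Gamma_0$ with $Z^\eps(\gamma')\subset Z^\eps(\gamma)$ is a sub-history of $\gamma$.
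\end{itemize}
\end{Lem}

By \eqref{change} and dominated convergence, $\mu^{-1}\int(\varphi^\eps)^2dS\to\|\varphi\|^2_\cH$. By Lemma \ref{wick}, the variables $\bI(\varphi)$ are therefore asymptotically jointly Gaussian, and their covariance converges to the scalar product of $\cH$.

\subsection{The limiting isometry}
Define the weight
\[
w_t(\gamma)=\prod_{j\geq2,\ t_j<t}\operatorname{sign}(b_j)\ \exp\Big(-\int_0^{\min(t,t_1)}\sum_ia(v_i(t'))\,dt'\Big),
\]
where the sum runs over the particles present at time $t'$. If $t_1>t$, let $\gamma^t$ be the part of $\gamma$ after time $t$, shifted by $-t$. For $(h,\varphi)\in\cH$ set
\[
\cV_t(h,\varphi)=\Big(e^{tL}h,\ w_t(\gamma)\big[\indc_{t_1<t}\,\Delta h_{t-t_1}(x,v_1,v_2,\omega_1)+\indc_{t_1>t}\,\varphi(\gamma^t)\big]\Big).
\]
The semigroup property of $\cV_t$ is immediate.

Consider the branching process in which, backward in time, each particle undergoes real and virtual adjunctions, each kind at rate $a(v)$. Under $w_t^2d\gamma$, the vertices $j\geq2$ before time $t$ are distributed as the jumps of this process. The process does not explode: a jump increases $\sum_i(1+|v_i|^2)$ by $1+|u_j|^2$, so this sum grows in mean at most exponentially. Integrating over these vertices therefore gives $1$. Together with \eqref{energy}, this shows that \emph{$\cV_t$ is an isometry of $\cH$}. In particular, for $g,h\in L^2_M$,
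\begin{equation}\label{cov}
\langle\cV_{t'}g,\cV_{t'+t}h\rangle_\cH=\langle g,e^{tL}h\rangle ,
\end{equation}
which is the covariance of $\zeta$.

\subsection{Pullback of observables}

\begin{Prop}\label{pullback}
For $\varphi,\psi\in\cD$ and $t\geq0$,
\[
\limsup\|\bI(\varphi)\circ\Phi_t-\bI(\psi)\|_2\leq\|\cV_t\varphi-\psi\|_\cH .
\]
\end{Prop}

\begin{proof}
\underline{Step 1: reduction to a weak limit.} It suffices to treat $t\leq t_*$, for some $t_*>0$ depending only on $d$. Indeed, composition with $\Phi_t$ preserves $\|\cdot\|_2$. So the inequality for two times implies it for their sum, by the triangle inequality and the density of $\cD$. Now expand the square of the left-hand side. Since $\cV_t$ is an isometry, Lemma \ref{wick} reduces the claim to
\begin{equation}\label{weak}
\mu^{-1}\E\big[I(\varphi^\eps)\circ\Phi_t\ \tilde I(\psi^\eps)\big]\to\langle\cV_t\varphi,\psi\rangle_\cH,\qquad t\leq t_* .
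\end{equation}

\underline{Step 2: the Duhamel series.} Let $G(t,\cdot)$ be the correlation functions, relative to $\nu$, of the measure $\tilde I(\psi^\eps)\P$ transported by $\Phi_t$. The expectation in \eqref{weak} equals
\begin{equation}\label{incl}
\int\varphi^\eps(S)\sum_{B\subset S}(-1)^{|S\setminus B|}G(t,B)\,dS .
\end{equation}
By \eqref{corr}, $G(t,\emptyset)=0$ and $|G(0,S)|\leq C2^{|S|}$. The iterated Duhamel formula holds almost everywhere for such measurable data \cite{La,Sim}. It reads
\[
G(t,B)=\sum_{k\geq0}\ \sum_{\text{parents}}\int G(0,Z^\eps(0))\prod_{j}M(u_j)\,b_j\,dt_jdu_jd\omega_j .
\]
Here $Z^\eps(0)$ is obtained from $B$ at time $t$ by $k$ adjunctions as above, with two differences. The particles follow the hard sphere flow between adjunctions, and adjunctions which create an overlap are discarded.

By Lanford's estimate \cite{La}, the term of order $k$ is absolutely bounded by $C^{|B|}e^{|V_B|^2/8}(C_0t)^k$, where $V_B$ is the vector of velocities in $B$ and $C_0$ depends only on $d$. The bound comes from a majorant of the integrand which does not depend on $\eps$. We take $t_*=1/(2C_0)$. By \eqref{change} and dominated convergence, we may then pass to the limit in \eqref{incl} term by term, and rearrange the resulting series.

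The pseudo-trajectory is itself a history if $S$ is a singleton and $k\geq1$. If $S=Z^\eps(\gamma)$, it extends $\gamma$ into a longer history. By Lemma \ref{generic}(ii), for almost all parameters there is no recollision or overlap when $\eps$ is small. Moreover, by \eqref{rho} and \eqref{corr}, $G(0,Z^\eps(0))$ converges to the sum of the values of $\psi$ on the single leaves and on the sub-histories whose leaves descend from $B$. For each term of this sum, call the selected leaves \emph{marked}. Call a particle \emph{unmarked} if no marked leaf descends from it.

\underline{Step 3: summation.} We use three rules.
\begin{itemize}
\item[(a)] The adjunctions on an unmarked particle and on its descendants have total weight $1$. Indeed, if there is at least one, the earliest has zero integral, because $b_j$ is odd in $\omega_j$.
\item[(b)] By (a), an erased vertex on a particle of velocity $v$ has weight $-a(v)dt$. Summing over the erased vertices gives the exponential in $w_t$. The kept vertices give the signs in $w_t$, and the measure $d\gamma$.
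\item[(c)] Suppose that all marked leaves descend from one particle at time $t$. Follow them backward to the time $t'$ of the root of the sub-history, with $t'=0$ for a single leaf. At each vertex on the way, they descend from one of the two incoming particles, and the other one is unmarked. By (a), the sum over these vertices is the Duhamel expansion of the linearized Boltzmann equation around free transport. Lanford's estimate makes it converge in $L^2_M$ with polynomial weights. Integrating it against $h$ thus replaces $h$ by $h_{t-t'}$.
\end{itemize}

Let first $\varphi=h\in C_c(\D)$. By (c), the single leaves contribute $\langle e^{tL}h,\psi\rangle_{L^2_M}$. For a sub-history with root at time $t_1<t$, rule (c) leaves at the root the factor $h_{t-t_1}(x,v)M(v)M(u)(u-v)\cdot\omega$. Written in terms of the incoming velocities and symmetrized, it becomes
\[
\tfrac12\Delta h_{t-t_1}\,M(v_1)M(v_2)((v_1-v_2)\cdot\omega_1)_+ .
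\]
With (b), this proves \eqref{weak} in this case.

Let now $\varphi\in C_c(\Gamma)$ and $S=Z^\eps(\gamma)$. Let $B'\subset B$ be the set of particles at time $t$ from which a marked leaf descends. By (a), the total contribution of a given $B'$ does not depend on $B$. The alternating sum in \eqref{incl} therefore keeps only $B'=S$. The corresponding sub-histories keep every vertex of $\gamma$: they are the histories $\gamma'$ with $(\gamma')^t=\gamma$. By (b), their contribution is $\int\indc_{t_1>t}\,w_t(\gamma')\varphi((\gamma')^t)\psi(\gamma')d\gamma'$. This completes the proof of \eqref{weak}.
\end{proof}

For $\varphi=\psi=h\in C_c(\D)$, the terms $k\geq1$ in Step 2 contribute $O(t)$ to the left-hand side of \eqref{weak}, uniformly in $\eps$. The term $k=0$ is $\int h(x,v)h(x-tv,v)M\,dx\,dv+O(\eps)$. This proves \eqref{cont} for such $h$. By density and Lemma \ref{wick}(iii), \eqref{cont} holds for all $h\in L^2_M$, and so does
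\begin{equation}\label{approx}
\limsup\|\zeta^\eps_t(h)-\bI(\psi)\|_2\leq\|\cV_th-\psi\|_\cH,\qquad\psi\in\cD .
\end{equation}

\section{The effect of a kick}\label{s:kick}

Let $Q$ denote the average over the kick, acting on functions of finite sets. A history is \emph{deep} if one of the two root particles is the parent of at least $K$ real vertices. An element of $C_c(\Gamma)$ is deep if it is supported on deep histories. The following estimate is proved in Section \ref{s:geom}.

\begin{Lem}\label{amplify}
If $\varphi\in C_c(\Gamma)$ is deep, then $\mu^{-1}\int(Q\varphi^\eps)^2dS\to0$.
\end{Lem}

\begin{proof}[Proof of Proposition \ref{p:kick}]
\underline{Step 1: late observables are deep.} Let $\Pi h=0$. By \eqref{energy}, the part of $\cV_th$ carried by $\D$ and by the histories with $t_1\leq t/2$ has squared norm $\|h_{t/2}\|^2$. In the branching process, particle $1$ undergoes real adjunctions at a rate at least $a_0$. Hence the histories with $t_1>t/2$ which are not deep carry a squared norm at most
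\[
\|h\|^2\sum_{k<K}e^{-a_0t/2}\frac{(a_0t/2)^k}{k!}.
\]
By \eqref{decay}, both quantities vanish as $t\to\infty$. So, if $s$ is large, for all $k\geq s$ and $j\leq r$ there is a deep $\varphi_{kj}\in C_c(\Gamma)$ with $\|\cV_{k\tau}h_j-\varphi_{kj}\|\leq2\eta$.

Fix $\ell>s$ and let $\mathbf F=(\bI(\varphi_{kj}))_{s\leq k<\ell,\,j\leq r}$. Let $\fg'$ be the centered Gaussian law whose covariance is the Gram matrix of the $\varphi_{kj}$. By \eqref{approx} and \eqref{cov},
\begin{equation}\label{close}
\limsup\E\dist(\bB,\mathbf F)\leq2\eta,\qquad\fd(\fg,\fg')\leq2\eta .
\end{equation}

\underline{Step 2: two replicas.} Let $\varphi$ be a linear combination of the $\varphi_{kj}$, and $F=\bI(\varphi)$. Let $\kappa',\kappa''$ be two independent kicks, whose Gaussian vectors we regard as marks. Then $F\circ\kappa'-F\circ\kappa''$ is the normalized and centered Wick product of the marked local kernel $\varphi^\eps\circ\kappa'-\varphi^\eps\circ\kappa''$. For this kernel, Lemma \ref{amplify} gives
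\[
\sigma_\eps^2=\frac2\mu\int(\varphi^\eps)^2dS-\frac2\mu\int(Q\varphi^\eps)^2dS\to2\|\varphi\|^2 .
\]
By Lemma \ref{wick}(ii),
\[
\E|Qe^{iF}|^2=\E e^{i(F\circ\kappa'-F\circ\kappa'')}\to e^{-\|\varphi\|^2},\qquad\E\,Qe^{iF}=\E e^{iF}\to e^{-\|\varphi\|^2/2}.
\]
Therefore $Qe^{iF}\to e^{-\|\varphi\|^2/2}$ in $L^2(\P)$. In other words, the conditional characteristic function of $\mathbf F\circ\kappa$ given $Z$ converges in $L^2(\P)$, at each frequency, to that of $\fg'$. Along subsequences it converges almost surely at almost every frequency, so L\'evy's theorem gives $\E\,\fd(\Law(\mathbf F\circ\kappa|Z),\fg')\to0$. Since $\kappa$ preserves $\P$, the proposition follows from \eqref{close}.
\end{proof}

\section{Shadowing a kicked orbit}\label{s:shadow}

The number $N$ is part of the symbol. By \eqref{rho} and Lemma \ref{wick}(iii), it lies in $[\mu/2,2\mu]$ with probability tending to $1$. In this section and the next we condition on such a value of $N$, and all estimates are uniform in $N$. Let $\P_N$ be the conditioned measure and $W$ its density. Since $N\eps^d\to0$, its $k$-particle marginals are at most $2^kM^{\otimes k}$, and $|\log W|\leq|V|^2/2+CN$ on its support. We set
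\[
\cJ_T(Z)=\Big|\det\frac{\partial X(T)}{\partial V(0)}\Big| .
\]

\subsection{Two consequences of convexity}
The facts below are classical for semi-dispersing billiards; see \cite{Wo} for the first and \cite{BFK} for the second.

\begin{Lem}\label{convex}
\begin{itemize}
\item[(i)] Let $(\bx,\bv)$ solve the linearized flow along an orbit with transversal collisions. Then $t\mapsto|\bx(t)|$ is continuous and convex, and
\[
\bx\cdot\bv(t_2)-\bx\cdot\bv(t_1)\geq\int_{t_1}^{t_2}|\bv|^2dt .
\]
\item[(ii)] Such an orbit on $[0,k\tau]$ is determined by $\alpha_0,\dots,\alpha_{k-1}$ and by its endpoints $X(0),X(k\tau)\in\T^{dN}$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Between collisions, $\dot\bx=\bv$ and $\bv$ is constant. Consider a collision with a cylinder of outer normal $\mathsf n$ and second fundamental form $\mathsf K\geq0$. Differentiating the reflection law shows that $\bx$ is reflected. It also shows that $\bx\cdot\bv$ increases by $2|V\cdot\mathsf n|\,y\cdot\mathsf Ky$, where $y=\bx-V(\mathsf n\cdot\bx)/(\mathsf n\cdot V)$. As $d|\bx|/dt=\bx\cdot\bv/|\bx|$, both claims follow.

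(ii) The data determine the lifted endpoints and the sequence of cylinders. Let $P_0,\dots,P_{m+1}$ be the corners of one such orbit, endpoints included, and let $e_l$ be the direction of $[P_l,P_{l+1}]$. Then $e_l-e_{l-1}$ is a positive multiple of the outer normal at $P_l$. For a second orbit with corners $P'_l$, convexity gives $(e_{l-1}-e_l)\cdot(P'_l-P_l)\geq0$. Summing by parts,
\[
\sum_l|P'_{l+1}-P'_l|\geq\sum_le_l\cdot(P'_{l+1}-P'_l)\geq\sum_l|P_{l+1}-P_l| .
\]
By symmetry, equality holds throughout. So the two orbits have the same initial direction and the same length, hence the same initial velocity.
\end{proof}

\subsection{Regular orbits}
Let $T=n'\tau$ with $n\leq n'\leq2n$. Introduce the fine step $\delta=\tau/\lceil\eps^{-q}\rceil$, where $q$ is a large integer depending only on $d$. We require $N,T,\eps^{-d}\leq\delta^{-1/100}$; one more condition on $q$ appears in Section \ref{s:entropy}. Put $R=T/\delta$ and $Z_k=\Phi_{k\delta}Z$.

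We call $Z$ \emph{regular} if $|V|<\eps^{-d}$ and the following conditions hold for $0\leq k\leq R$.
\begin{itemize}
\item[(R1)] All distances between particles of $Z_k$ exceed $\eps+\delta^2$.
\item[(R2)] At most one pair is at distance $\leq\eps+\delta^{3/4}$.
\item[(R3)] For such a pair, $|(x_i-x_j)\cdot(v_i-v_j)|>\delta^{1/2}$.
\item[(R4)] If $k\delta\in\tau\Z$, then $Z_k$ is at distance more than $\delta^2$ from the boundaries of the cells.
\end{itemize}
The regular set is open. For a given $k$, stationarity bounds the probabilities of failure by constants times $N^2\delta^2$, $N^4\delta^{3/2}$, $N^2\delta^{5/4}/\eps$ and $N\delta^2\eps^{-d}$, respectively. The condition on $|V|$ fails with exponentially small probability. Hence
\begin{equation}\label{irr}
\P_N(Z\text{ is not regular})\leq\delta^{1/5}.
\end{equation}

Along a regular orbit, only the pair in (R2) can collide during a fine step. In free flight, the scalar product in (R3) varies by at most $4\eps^{-2d}\delta\ll\delta^{1/2}$. So each fine step contains at most one collision. This collision has normal velocity at least $\delta$, and by (R1) it occurs at least $\delta^3$ away from the ends of the step. If there is no collision, the distance of the pair is monotone and stays above $\eps+\delta^2$.

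The implicit function theorem now gives a constant $C$ with the following property. On the ball of radius $\delta^C$ around $Z_k$, the map $\Phi_\delta$ is smooth, it involves the same cylinder as for $Z_k$ (if any), and its first two derivatives are bounded by $\delta^{-C}$.

\subsection{The boundary value problem}
Shadowing by a fixed point argument is the usual route to the stochastic stability of hyperbolic systems \cite{Ki}. Here Lemma \ref{convex} replaces uniform hyperbolicity, at the price of polynomial losses.

\begin{Lem}\label{bvp}
There is $C_1=C_1(d,\tau)$ such that the following holds for small $\eps$.
\begin{itemize}
\item[(i)] If $Z$ is regular, the set of points which have the same symbols $\alpha_0,\dots,\alpha_{n'-1}$ as $Z$ has probability at least $\delta^{C_1N}W(Z)/\cJ_T(Z)$.
\item[(ii)] Let $n'>n$ and $\lambda\leq\delta^{C_1}$, and fix $U$ with $|U|\leq\eps^{-d}$. There is an injective map $\Psi$ on the regular set such that $\P_N(\Psi(A))\geq(1-\delta)\P_N(A)$ for every measurable set $A$ of regular points. The orbit of $\Psi(Z)$, kicked at time $n\tau$, has the same $n'$ symbols as the orbit of $Z$.
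\end{itemize}
\end{Lem}

\begin{proof}
Let $\bZ=(Z_0,\dots,Z_R)$ be a regular orbit. For sequences $\bZ'$ near $\bZ$ define
\[
\cE(\bZ')=\big(X'_0,\ X'_R,\ (Z'_{k+1}-\Phi_\delta Z'_k)_{0\leq k<R}\big).
\]
This is a map between spaces of the same dimension. The change of variables from $\bZ'$ to $Z'_0$ and the differences $Z'_{k+1}-\Phi_\delta Z'_k$ is triangular, with determinant $1$. Thus, on true orbits, $|\det D\cE|=\cJ_T$.

We claim that $\|D\cE(\bZ)^{-1}\|\leq\delta^{-C}$. Let $(\bx_k,\bv_k)_k$ be a tangent vector. Let $b$ be the largest norm of its entries, and $e$ the sum of the norms of the entries of its image by $D\cE(\bZ)$. Extend it to $[0,T]$ by the linearized flow on each fine step. The jumps at the times $k\delta$ and the values $\bx_0,\bx_R$ have total size $e$. Summing Lemma \ref{convex}(i) over the steps, we get
\[
\int_0^T|\bv|^2dt\leq Ce(b+e).
\]
The derivative of $|\bx|$ is at most $|\bv|$, and $\bv$ is constant during a time $\delta^3$ on each side of $k\delta$. Therefore
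\[
|\bx_k|\leq e+\Big(T\int_0^T|\bv|^2\Big)^{1/2},\qquad|\bv_k|\leq e+\Big(\delta^{-3}\int_0^T|\bv|^2\Big)^{1/2}.
\]
It follows that $b^2\leq\delta^{-C}e(b+e)$, so $b\leq\delta^{-C}e$. This proves the claim.

Choose $\beta\geq2$ so that $\delta^{-\beta}$ bounds the dimension, $\|D\cE(\bZ)^{-1}\|$, and the first two derivatives of $\cE$ on the ball of radius $\delta^\beta$ around $\bZ$. On the ball $\mathcal B$ of radius $\delta^{4\beta}$ we have $\|D\cE(\bZ)^{-1}D\cE-{\rm Id}\|\leq\delta^{2\beta}$. Hence $\cE$ is injective on $\mathcal B$, and its image contains the ball of radius $\delta^{5\beta}/2$ around $\cE(\bZ)$. On $\mathcal B$, both $\det D\cE$ and $W(Z'_0)$ vary by a factor $1+O(\delta^\beta)$. By (R4), all orbits in $\mathcal B$ have the same symbols.

(i) Consider the true orbits in $\mathcal B$ whose endpoints lie in the cube of side $\delta^{6\beta}$ centered at $(X_0,X_R)$. Their initial data fill a volume at least $\delta^{12\beta dN}/(2\cJ_T(Z))$, on which $W\geq W(Z)/2$.

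(ii) Define $\cE_\kappa$ like $\cE$, with $\kappa\circ\Phi_\delta$ in place of $\Phi_\delta$ on the step which ends at time $n\tau$. If $\lambda\leq\delta^{9\beta}$, then $\cE_\kappa-\cE$ has $C^1$ norm at most $\delta^{7\beta}$ on $\mathcal B$. So the equation $\cE_\kappa(\bZ')=\cE(\bZ)$ has a unique solution in $\mathcal B$, and it lies within $2\delta^{6\beta}$ of $\bZ$. This solution is a kicked orbit, with the same endpoints and the same symbols as $\bZ$. Set $\Psi(Z)=Z'_0$.

By local uniqueness, $\Psi$ is smooth. Since it preserves the endpoints, its Jacobian is $|\det D\cE(\bZ)/\det D\cE_\kappa(\bZ')|=1+O(\delta^\beta)$. Two regular points with the same image have the same symbols and the same endpoints, so they coincide by Lemma \ref{convex}(ii). The measure estimate follows by a change of variables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:shadow}]
Choose $K$ so that $\eps^{K+1/2}\leq\delta^{C_1}$ for small $\eps$. Apply Lemma \ref{bvp}(ii) with $n'=n+\ell$, starting from time $-n\tau$. For every set of itineraries, its probability for the kicked orbit is at least $1-\delta$ times its probability for a regular true orbit. By \eqref{irr}, the total variation distance is at most $\delta+\delta^{1/5}$. It remains to average over $N$ and $U$; the event $|U|>\eps^{-d}$ has vanishing probability.
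\end{proof}

\section{Removing the remote past}\label{s:entropy}

Let $H_k$ be the Shannon entropy of $(\alpha_0,\dots,\alpha_{k-1})$ under $\P_N$, and let $\mathsf h=\lim_{k\to\infty}H_k/k$. Entropy formulas for billiards express such rates through the expansion of wave fronts \cite{Ch}. We need a finite-time version, with an error which is polynomial in $1/\eps$. It requires no lower bound on the Lyapunov exponents.

\begin{Prop}\label{excess}
One has $H_1<\infty$ and $H_n-n\mathsf h\leq CN|\log\eps|$.
\end{Prop}

\begin{proof}
Put $T=n\tau\geq1$ and $J(t)=\E_N\log\cJ_t$. Let $\mathsf p_k(Z)$ be the probability of the itinerary $(\alpha_0,\dots,\alpha_{k-1})(Z)$, so that $H_k=-\E_N\log\mathsf p_k$.

\underline{Step 1: coding a symbol.} Let $\mathsf m$ be the number of collisions in $(0,\tau]$, and $\Lambda=\log((2+|V|)/\eps)$. A symbol is described by $O(N+\mathsf m)$ integers of size at most $e^{C\Lambda}$. Giving each integer $k$ a weight proportional to $(1+|k|)^{-2}$, we obtain a sub-probability $\pi$ on the symbols with $-\log\pi(\alpha)\leq CN(1+\mathsf m)\Lambda$.

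For $\sigma\leq1$, let $\mathsf m_\sigma$ count those collisions which are followed by another one within a time $\sigma$. Then $\mathsf m\leq2/\sigma+\mathsf m_\sigma$. By stationarity, the mean of a sum over collisions is an integral over the contact sets $\{|x_i-x_j|=\eps\}$, against $\tau W$ times the normal velocity. At a collision counted by $\mathsf m_\sigma$, either $\sigma|V|\geq1/10$, or a second pair is at distance at most $\eps+2\sigma|V|$. The bound on the marginals thus gives $\E_N[\mathsf m_\sigma\Lambda]\leq\eps^{-C}\sigma$.

Let $A$ be an event of probability at most $p\leq1$. Taking $\sigma=p^{1/4}$ and using the Cauchy--Schwarz inequality, we find
\begin{equation}\label{code}
\E_N[-\indc_A\log\pi(\alpha)]\leq\eps^{-C}(p^{1/2}/\sigma+\sigma)=2\eps^{-C}p^{1/4},
\end{equation}
where $C$ depends only on $d$. With $p=1$, this shows that $H_1<\infty$.

\underline{Step 2: lower bound.} By Lemma \ref{convex}(ii), the map $Z\mapsto(X(0),X(k\tau))$ is injective, up to a null set, on each set where the itinerary is constant. Its Jacobian is $\cJ_{k\tau}$, and its range has volume at most $1$. Summing over the itineraries gives $\E_N[\mathsf p_k\cJ_{k\tau}/W]\leq1$. By Jensen's inequality,
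\begin{equation}\label{lower}
J(k\tau)\leq H_k+CN .
\end{equation}

\underline{Step 3: superadditivity.} If $\bx(0)=0$, the convexity of $|\bx|$ gives
\[
|\bx(t)|\geq t|\bv(0)|,\qquad\bx(t)\cdot\bv(t)\geq|\bx(t)|^2/t .
\]
In particular $\cJ_t\geq1$ for $t\geq1$. Write the differentials of the flow on $[0,t]$ and on $[t,2t]$ as block matrices $\big(\begin{smallmatrix}A_i&B_i\\C_i&D_i\end{smallmatrix}\big)$, $i=1,2$. Then
\[
\cJ_{2t}=|\det B_2|\,\big|\det(B_2^{-1}A_2+D_1B_1^{-1})\big|\,|\det B_1| .
\]
We have just seen that the quadratic form of $D_1B_1^{-1}$ is at least $1/t$. The same holds for $B_2^{-1}A_2$, by considering the solutions with $\bx(2t)=0$. All singular values of the sum are therefore at least $2/t$, and $J(2t)\geq2J(t)-dN\log t$. Iterating and using \eqref{lower}, we obtain
\begin{equation}\label{rate}
n\mathsf h=\lim_{j\to\infty}2^{-j}H_{2^jn}\geq J(T)-dN(1+\log T).
\end{equation}

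\underline{Step 4: upper bound.} Apply Lemma \ref{bvp}(i) with $n'=n$. Since $\log\cJ_T\geq0$, the regular points contribute at most $J(T)+CN|\log\eps|$ to $H_n$. For the other points, write
\[
-\log\mathsf p_n\leq-\sum_{k<n}\log\pi(\alpha_k)+\frac{\prod_{k<n}\pi(\alpha_k)}{\mathsf p_n}.
\]
The last term has mean at most $1$. By \eqref{irr}, \eqref{code} and stationarity, the irregular points contribute at most $2n\eps^{-C}\delta^{1/20}+1$. We fix $q$ so large that this is at most $2$. Thus $H_n\leq J(T)+CN|\log\eps|$, and we conclude with \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:entropy}]
For a stationary sequence of finite entropy, $H(\alpha_0|\cP)=\mathsf h$ and $H(\alpha_0|\cR)\leq H_n/n$. By the chain rule,
\[
H(\alpha_0,\dots,\alpha_{\ell-1}|\cR)-H(\alpha_0,\dots,\alpha_{\ell-1}|\cP)\leq\ell\Big(\frac{H_n}n-\mathsf h\Big)\leq C\ell\,\eps|\log\eps| .
\]
The left-hand side is the mean relative entropy of the two conditional laws. Pinsker's inequality and an average over $N$ finish the proof.
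\end{proof}

\section{Geometric estimates}\label{s:geom}

\subsection{Proof of Lemma \ref{generic}(i)}
We integrate the successive encounters by translations, as in \cite[Section 7]{BGSS}. On the support of $\varphi$, the times, the velocities and the number of leaves are bounded. Given its leaves, a history is determined by a labelling, by the parents and the signs, and by a vector of $\Z^d$ at each vertex, which accounts for periodicity. The number of such choices is bounded, so $|\varphi^\eps|\leq C$.

Fix these choices, the points of $A$, and the velocities of the points of $Y$. Forward in time, each vertex merges two groups of leaves. Exactly $|A|-1$ of these mergers join two groups which both meet $A$, and we drop the corresponding constraints. Each of the other $|Y|$ mergers involves a group disjoint from $A$. We take as a variable the translation of that group relative to the other one. This change of the position variables of $Y$ preserves volume.

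Given the variables of the earlier mergers, the encounter confines the new variable to a tube of volume $O(\eps^{d-1})$. Integrating from the last merger to the first gives $(C\mu\eps^{d-1})^{|Y|}=C^{|Y|}$. This proves \eqref{local}. \qed

\subsection{Proof of Lemma \ref{generic}(ii)}
Set first $\eps=0$. We associate with $\gamma$ a family of free trajectories, called \emph{rays}. There is one ray for each leaf. There are also two rays for each vertex, including the root and the virtual vertices: they pass through it with the two scattered velocities. Each vertex is then incident to two incoming and two scattered rays, and the incidence graph is a tree.

\emph{For almost every $\gamma$, two distinct rays meet only at a vertex incident to both.} To see this, explore the tree starting from any ray $\mathsf r$. Scattering preserves Lebesgue measure. Hence $d\gamma$ is absolutely continuous in the following coordinates: the position and velocity of $\mathsf r$ and, for each new vertex, its time, its vector $\omega$, and the velocity of the partner of the ray already known. By \eqref{scatt}, each of the three new rays at this vertex has a conditionally absolutely continuous velocity. The velocities for which a ray through a given space-time point meets $\mathsf r$ at another time lie on countably many curves. They form a null set because $d\geq2$. Finally, by induction, a new vertex almost surely does not lie on $\mathsf r$ unless it is incident to it. This proves the assertion.

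For $\eps>0$ the rays are translated by $O(\eps)$. On a bounded time interval and for small $\eps$, two rays thus come within distance $\eps$ only near a common vertex. There, the two incoming rays have a single incoming contact. This gives the first claim of the lemma.

Let $\gamma'\in\Gamma_0$ have its leaves among those of $\gamma$. By induction forward in time, the particles of $\gamma'$ move on rays, and each vertex of $\gamma'$ is a vertex of $\gamma$. Of the four rays at a vertex of $\gamma$, only the one followed by the surviving particle of $\gamma$ has later vertices. Before the root of $\gamma'$, every particle of $\gamma'$ still has an encounter to make. So when such a particle reaches a vertex of $\gamma$, there are two possibilities. Either $\gamma'$ uses this vertex, with the same survivor and the same sign. Or $\gamma'$ ignores it, the vertex is virtual, and the particle is its parent. This is the definition of a sub-history. \qed

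\subsection{Proof of Lemma \ref{amplify}}
Label the histories so that particle $1$ is the parent of at least $K$ real vertices. Up to relabelling, $|\varphi^\eps|$ is bounded by a constant times a finite sum of indicator functions of sets $E=\{Z^\eps(\gamma):\gamma\in\Gamma_0\}$. Here $\Gamma_0$ is a compact set of labelled histories, with fixed parents and signs.

The operator $Q$ preserves positivity. It is the tensor product of one-particle Mehler operators $Q_i$, which are self-adjoint with spectrum in $[0,1]$. In $L^2(\nu^{\otimes m})$ we therefore have
\[
\|Q\indc_E\|^2\leq\langle\indc_E,Q_1\indc_E\rangle\leq\mu\int_{\Gamma_0}\int\indc_E\big(Z^\eps(\gamma,u)\big)M(u)\,du\,d\gamma ,
\]
where $Z^\eps(\gamma,u)$ is $Z^\eps(\gamma)$ with the velocity $v$ of leaf $1$ replaced by $v\cos\lambda+u\sin\lambda$. It suffices to show that, for almost every $(\gamma,u)$, this configuration is not in $E$ when $\eps$ is small.

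Suppose that it is in $E$ along a sequence $\eps\to0$. By the previous subsection, the successive partners of particle $1$ follow the same rays as in $\gamma$. As long as the perturbation of particle $1$ is $o(1)$, its encounters with them can only occur near the original vertices. Virtual vertices do not affect its motion.

Let $t^{(0)}=0$, and let $t^{(1)}<\dots<t^{(K)}$ be the times of its first $K$ real vertices. We claim that, after the $j$-th of them, its velocity and position are perturbed by
\begin{equation}\label{pert}
\lambda\eps^{-j}(e_j+o(1))\qquad\text{and}\qquad\lambda\eps^{-j}\big((t-t^{(j)})e_j+o(1)\big),
\end{equation}
where $e_j\neq0$ does not depend on $\eps$. For $j=0$ this holds with $e_0=u$.

Assume \eqref{pert} for some $j<K$. At time $t^{(j+1)}$ the displacement $y$ is $O(\eps^{3/2})=o(\eps)$. Let $w$ be the incoming velocity of particle $1$ relative to its partner, and $\omega$ the contact vector. To leading order, $\omega$ changes by
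\[
\omega'=-\frac1\eps\Big(y-\frac{y\cdot\omega}{w\cdot\omega}\,w\Big)\in\omega^\perp ,
\]
and the outgoing velocity changes by $-(w\cdot\omega')\omega-(w\cdot\omega)\omega'$. The perturbations of the incoming velocity and of the collision point are smaller by a factor $\eps$. This gives \eqref{pert} for $j+1$, with $e_{j+1}$ the image of $e_j$ by a linear map whose kernel is $\R w$. Now explore the tree of rays starting from leaf $1$. The vector $e_j$ is known before the partner is discovered, and the velocity of the partner is conditionally absolutely continuous. So almost surely $e_j\notin\R w$, and $e_{j+1}\neq0$.

After its $K$-th real vertex, particle $1$ has a next vertex, which may be the root. Its displacement there is of order $\lambda\eps^{-K}=\eps^{1/2}$, in the direction $e_K$. As above, this direction is almost surely not parallel to the relative velocity. The two particles then remain at a distance of order $\eps^{1/2}\gg\eps$, and the encounter does not occur. This is a contradiction. \qed

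\section{Expectation and variance of Wick products}\label{s:static}

We prove Lemma \ref{wick}. Marks play no role in the argument.

\subsection{The Poincar\'e inequality}
For small $\eps$ and every $F\in L^2(\P)$,
\begin{equation}\label{poincare}
\operatorname{Var}F\leq2\int\E\big[\chi(\xi\cup\{z\})(D_zF)^2\big]\nu(dz).
\end{equation}
This is known \cite{Wu}, and we recall a short proof. The integral is the Dirichlet form of a process reversible for $\P$: particles die at rate $1$, and are born with intensity $\nu$ where there is room. Couple two copies with the same clocks. Each discrepancy dies at rate $1$ and creates new ones at rate $O(\eps)$. Since $N$ is bounded for fixed $\eps$, the copies differ at time $t$ with probability at most $C_\eps e^{-t/2}$. By the spectral theorem, the gap is at least $1/2$.

Applied to $\zeta=\zeta_0^\eps(h)$, inequality \eqref{poincare} gives the first part of (iii). For bounded $h$, applying it to $\zeta^p$ gives
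\[
\E\zeta^{2p}\leq(\E\zeta^p)^2+C\,\E(1+|\zeta|)^{2p-2}.
\]
The second part of (iii) follows by induction on $p$.

\subsection{Proof of Lemma \ref{wick}(i)}
For $A\neq\emptyset$, set $\Sigma_A=\sum_{B\subset\xi}\int|f(A\cup B\cup Y)|dY$. Each moment of $\Sigma_A$ is bounded uniformly in $A$ and $\eps$. To see this, expand the power and use \eqref{gnz} with $\chi\leq1$. Then integrate the new points of each factor by \eqref{local}, starting from the last factor. We also have
\begin{equation}\label{DI}
D_AI(f)=\sum_{B\subset\xi}\int(-1)^{|Y|}f(A\cup B\cup Y)\,dY ,
\end{equation}
so $|D_AI(f)|\leq\Sigma_A$. By \eqref{poincare}, $\operatorname{Var}I(f)\leq C\mu$. By \eqref{gnz} and \eqref{rho},
\begin{equation}\label{mean}
\E I(f)=\int f(S)\sum_{B\subset S}(-1)^{|S\setminus B|}\rho(B)\,dS=O(\eps\mu).
\end{equation}

Recall that $f$ vanishes on sets with an overlap. Thus, when $\chi(\xi\cup\{z\})=1$, the quantity $|D_z(I(f)-\tilde I(f))|$ is at most
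\[
\sum_{B\subset\xi}\int|f(\{z\}\cup B\cup Y)|\,\indc_{Y\text{ overlaps }\xi\setminus B}\,dY+\int_{y\text{ overlaps }z}\Sigma_{\{y\}}\,\nu(dy).
\]
The first term is bounded by $\Sigma_{\{z\}}$, and its mean is $O(\eps)$ by \eqref{gnz}. It therefore tends to zero in $L^2(\P)$, uniformly in $z$. The second term is $O(\eps)$ in $L^2(\P)$. By \eqref{poincare}, $\operatorname{Var}(I(f)-\tilde I(f))=o(\mu)$. Since $\E\tilde I(f)=0$, this is (i). \qed

\subsection{Proof of Lemma \ref{wick}(ii)}
We use integration by parts, as in the Malliavin--Stein method \cite{NP}. Let $\phi(x)=x$, or $\phi(x)=e^{i\theta x}$ with $|\theta|\leq1$. By Taylor's formula and the moment bounds on $\Sigma_A$,
\[
D_A\phi(F)=\mu^{-1/2}\phi'(F)\,D_AI(f)+O(1/\mu)\quad\text{in }L^1(\P),
\]
uniformly over the sets $A$ in the support of $f$. We insert this in \eqref{ibp}, and use (i), \eqref{rho} and $\int|f|dS\leq C\mu$. We obtain
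\[
\E[F\phi(F)]=\E\Big[\phi'(F)\ \frac1\mu\int f(A)\,D_AI(f)\,dA\Big]+o(1).
\]
By \eqref{DI}, the inner integral equals $\int f^2dA+I(g)$, where $g(S)=\int f(A)f(A\cup S)dA$ for $S\neq\emptyset$. Since $f$ is bounded, $g$ is a local kernel. Its variance bound and \eqref{mean} give $I(g)/\mu\to0$ in $L^2(\P)$. Hence
\[
\E[F\phi(F)]=\sigma_\eps^2\,\E\phi'(F)+o(1).
\]
The choice $\phi(x)=x$ gives the variance. The other choice gives
\[
\frac d{d\theta}\E e^{i\theta F}=-\theta\sigma_\eps^2\,\E e^{i\theta F}+o(1)
\]
uniformly for $\theta\in[0,1]$. Integrating this equation proves (ii). \qed

\end{document}
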